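\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\mathfrak{s}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}

\begin{document}

\title[Product sets of intervals modulo a prime]{On maximal product sets of intervals modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a prime $p$, let $R_k(N,p)$ be the number of residue classes modulo $p$ containing a product of $k$ integers from $\{1,\dots,N\}$. We prove that $R_2(N,p)\sim p$, as $p\to\infty$, if and only if
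$$\frac{N^2}{p(\log p)^{\delta}(\log\log p)^{3/2}}\longrightarrow\infty,\qquad \delta=1-\frac{1+\log\log 2}{\log 2}=0.086\ldots$$
This settles the ``almost all'' form of the multiplication table problem modulo a prime, for which Garaev and Garc\'ia required $N^2/(p\log p)\to\infty$. We obtain the corresponding characterization for three factors. For every $k$, we show that $R_k(N,p)$ has the order of the smaller of $p$ and the number of distinct products in the integers.
\end{abstract}

\maketitle

\section{Introduction}
Given integers $k\geq 2$ and $N\geq 1$, write $[N]:=\{1,\dots,N\}$. We call the products $a_1\cdots a_k$ with $a_i\in[N]$ the \emph{entries} of the $k$-fold multiplication table. Let $M_k(N)$ be the number of distinct entries, and let $R_k(N,p)$ be the number of residue classes modulo a prime $p$ which contain an entry. Thus
\begin{equation}\label{trivial}
R_k(N,p)\leq\min\{p,M_k(N)\}.
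\end{equation}
The order of $M_k(N)$ was found by Ford \cite{F} for $k=2$ and by Koukoulopoulos \cite{K} in general.

\begin{prop}\label{table}
Put $\sigma:=\frac{\log k}{k-1}$ and $\delta_k:=1-\frac{1+\log\sigma}{\sigma}$. Then
$$M_k(N)\asymp_k\frac{N^k}{(\log N)^{\delta_k}(\log\log N)^{3/2}}\qquad(N\geq 3).$$
\end{prop}
Here $\delta_2=0.0860\ldots$ and $\delta_3=0.2701\ldots$. An asymptotic formula for $M_2(N)$ has been announced by Green and Sawhney \cite{GS}.

The usual way to show that a product set is as large as possible is to bound its multiplicative energy. For intervals this loses a logarithm, because $ab=cd$ has $\asymp N^2\log N$ solutions in $[N]$. For example, if $A\subset[N]$ is a random set of density $\alpha$, Cilleruelo, Ramana and Ramar\'e \cite{CRR} showed that $|AA|\sim|A|^2/2$ when $\alpha^2\log N\to0$. Mastrostefano \cite{M} located the true threshold by first discarding the products with an unsuitable number of prime factors.

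The same logarithm appears in an older problem. It is conjectured that $R_2(N,p)\geq p-1$ for $N\geq p^{1/2+\eps}$ and large $p$; see \cite[\S3]{S}. Garaev \cite{G1} proved that $R_2(N,p)\sim p$ in this range, and pointed out the obstruction \eqref{trivial}. Garaev and Karatsuba \cite{GK} reached $N\geq p^{1/2}(\log p)^{1+\eps}$. The strongest result we know of is due to Garaev and Garc\'ia \cite{GG}.

\begin{prop}\label{GGprop}
If $N^2/(p\log p)\to\infty$, then $R_2(N,p)\sim p$.
\end{prop}
For $k=3,4$, Garaev \cite{G2} showed that $R_k(N,p)\sim p$ when $N^k\geq p^{1+\eps}$. Proposition \ref{GGprop} is the limit of the plain energy argument, and it leaves a gap of $(\log p)^{0.91\ldots}$ in the size of $N^2$. So one is led to ask:

\emph{Is \eqref{trivial} the only obstruction? For exactly which $N$ does the multiplication table occupy almost all classes modulo $p$?}

Our first result says that \eqref{trivial} always gives the right order.

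\begin{thm}\label{order}
Fix $k\geq2$. For all $N\geq1$ and all primes $p$ we have
$$R_k(N,p)\asymp_k\min\{p,M_k(N)\}.$$
Moreover, $R_k(N,p)\sim M_k(N)$ whenever $M_k(N)=o(p)$.
\end{thm}

Our main result answers the second question.

\begin{thm}\label{main}
Let $k\in\{2,3\}$ and $N=N(p)$. Then $R_k(N,p)\sim p$, as $p\to\infty$, if and only if
\begin{equation}\label{cond}
\frac{N^k}{p(\log p)^{\delta_k}(\log\log p)^{3/2}}\longrightarrow\infty,
\end{equation}
that is, if and only if $M_k(N)/p\to\infty$.

For $k\geq4$, condition \eqref{cond} is sufficient along any sequence of primes for which, with a fixed $0<\eta<1/k$, every non-principal character $\chi$ modulo $p$ satisfies
\begin{equation}\label{hyp}
\Big|\sum_{n\leq x}\chi(n)\Big|\leq xp^{-\eta}\qquad(x\geq p^{1/k-\eta}).
\end{equation}
\end{thm}

The necessity does not follow from \eqref{trivial}. It asserts that a table with $\lambda p$ distinct entries misses a positive proportion of the classes, however large the constant $\lambda$ is.

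\begin{rmk}
Put $h(p):=p^{1/2}(\log p)^{\delta_2/2}(\log\log p)^{3/4}$ and let $\omega(p)\to\infty$ arbitrarily slowly. By \eqref{trivial} and Theorem \ref{main}, for all but $o(p)$ classes $a$, the least value of $\max\{x,y\}$ over the positive solutions of $xy\equiv a\pmod p$ lies between $h(p)/\omega(p)$ and $h(p)\omega(p)$.
\end{rmk}

\begin{rmk}
For $k\leq3$, Burgess' bound \cite[Theorem 12.6]{IK} gives \eqref{hyp} with $\eta=10^{-3}$ for all large $p$. For larger $k$, \eqref{hyp} follows in the usual way if all Dirichlet $L$-functions are zero-free in a fixed half-plane $\Re s>\theta$ with $\theta<1$. This is the main statement of the recent preprint \cite{O}. Granting it, \eqref{cond} is sufficient for every $k$ along all primes. We make no use of \cite{O}, and we do not prove necessity for $k\geq4$.
\end{rmk}

\section{Notations and preliminaries}
\subsection{Notations}
We fix $k$ and write $\delta=\delta_k$. Implied constants may always depend on $k$. Observe that $1/k<\sigma\leq\log2$, that $e^{(k-1)\sigma}=k$, and that $e^{-\delta\sigma}=\sigma e^{1-\sigma}$. The letter $q$ denotes a prime, $\chi$ a character modulo $p$, and $\chi_0$ the principal character. An integer is \emph{$y$-smooth} if all its prime factors are $\leq y$, and \emph{$y$-rough} if all are $>y$. As usual, $\Omega$ counts prime factors with multiplicity and $\tau_k$ is the $k$-fold divisor function.

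Following \cite{F}, we group the primes into blocks. Let $y_0$ be a large constant depending on $k$. For $t\geq1$ let $y_t$ be the largest prime such that the \emph{block} $D_t$ of primes in $(y_{t-1},y_t]$ satisfies $\sigma_t:=\sum_{q\in D_t}1/q\leq\sigma$. Then $\sigma_t\geq\sigma-1/y_t$, and Mertens' theorem gives $\log y_t\asymp e^{\sigma t}$.

Let $\Omega_t(n)$ count the prime factors of $n$ in $D_t$, with multiplicity. For $0\leq i\leq t$ put
$$S_t(n):=\sum_{1\leq j\leq t}(\Omega_j(n)-1),\qquad H_{i,t}(n):=\max_{i\leq j\leq t}S_j(n)-S_t(n),$$
and $H_t:=H_{0,t}$. Multiplying $n$ by a prime $q$ lowers $H_{i,t}(n)$ by $0$ or $1$, and has no effect unless $y_i<q\leq y_t$.

Let $\mathcal V(s)$ be the set of vectors $(\lfloor\log s_1\rfloor,\dots,\lfloor\log s_k\rfloor)$ with $s_1\cdots s_k=s$, and put $g_t(s):=k^{-t}|\mathcal V(s)|$. A factorization of $ds$ is the termwise product of factorizations of $d$ and of $s$. Hence
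\begin{equation}\label{glip}
g_t(s)\ll g_t(ds)\ll\tau_k(d)g_t(s).
\end{equation}
Finally, set
$$\rho_t:=e^{-\delta\sigma t}(t+1)^{-3/2},\qquad V_t:=\prod_{q\leq y_t}(1-1/q)\asymp e^{-\sigma t}.$$
We write $\E_t$ for expectation with respect to the probability measure $\Pb_t(s):=V_t/s$ on the $y_t$-smooth integers. Under it, the exponents of distinct primes are independent.

\subsection{Preliminaries}
We need two sieve results and a ballot estimate.

\begin{lem}\label{henriot}
There is an absolute $\eps_0>0$ with the following property. Let $G\geq0$ satisfy $G(mn)\leq\min\{A^{\Omega(m)},m^{\eps_0}\}G(n)$ for coprime $m,n$. Let $x\geq2$ and $\mathfrak m:=(\log x)^{-1}\sum_{n\leq x}G(n)/n$. Then, for $1\leq h\leq x$,
$$\sum_{n\leq x}G(n)\ll_Ax\mathfrak m,\qquad\sum_{n\leq x}G(n)G(n+h)\ll_A\Big(\frac h{\varphi(h)}\Big)^{O_A(1)}x\mathfrak m^2.$$
\end{lem}
\begin{proof}
Apply \cite[Corollary 1]{H} and the remark after it on dyadic intervals above $\sqrt x$. The smaller $n$ are bounded trivially.
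\end{proof}

\begin{lem}\label{fund}
Let $m\geq1$ and $v\geq20m$. Let $\mathcal P$ be a set of primes $\leq z$, and let $\varrho$ be multiplicative with $0\leq\varrho(q)\leq\min\{m,q/2\}$ on $\mathcal P$. There are weights $\lambda_d^\pm\in[-1,1]$, supported on squarefree $d\leq z^v$ composed of primes from $\mathcal P$, such that
$$\sum_{d|n}\lambda_d^-\leq\one_{q\nmid n\ \forall q\in\mathcal P}\leq\sum_{d|n}\lambda_d^+$$
and
$$\sum_d\lambda_d^\pm\frac{\varrho(d)}d=\big(1+O(e^{O(m)-v})\big)\prod_{q\in\mathcal P}\Big(1-\frac{\varrho(q)}q\Big).$$
\end{lem}
\begin{proof}
This is the fundamental lemma \cite[Lemma 6.8]{FI} in dimension $2m$.
\end{proof}
We also use two standard facts. There are $\ll x/\log y$ integers up to $x$ that are $y$-rough when $x\geq y\geq2$. There are $\asymp x/\log y$ of them in $(x/2,x]$ when $\log x/\log y$ is large.

\begin{lem}\label{ballot}
Let $W_n=\sum_{i\leq n}(\xi_i-1)$, where the $\xi_i$ are independent Poisson variables of mean $1$. For integers $a,h\geq0$,
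$$\Pb\big(\max_{i\leq n}W_i\leq a,\ W_n=a-h\big)\ll(a+1)(h+1)(n+1)^{-3/2}.$$
For $a=h=0$ the two sides have the same order.
\end{lem}
\begin{proof}
A non-degenerate centred walk with finite variance stays $\leq a$ for $n$ steps with probability $\ll(a+1)/\sqrt n$; see \cite{Ko}. Split the steps into thirds. The first third stays $\leq a$, and the last third, read backwards, stays $\geq-h$. Given these two, the middle third has a prescribed sum, which has probability $\ll n^{-1/2}$. For the lower bound, $\Pb(W_n=0)\gg n^{-1/2}$, and if $W_n=0$ then some cyclic shift of the steps has all partial sums $\leq0$.
\end{proof}

We now transfer this to the integers. Let $\psi$ be multiplicative, with $\psi(q^e)=\tau_k(q^e)$ for $q\leq y_0$ and $\psi(q^e)=k^e$ for $q>y_0$. Note that $\tau_k\leq\psi$.

\begin{lem}\label{means}
Fix $\beta\in(1/\sigma,k]$. Uniformly for $0\leq i\leq t$:
\begin{enumerate}
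\item[(a)] if $G\geq0$ and $G(ds)\ll\psi(d)G(s)$, then $\E_t[G(s)s^{1/\log y_t}]\ll\E_tG$;
\item[(b)] $\E_t\beta^{-H_{i,t}}\ll_\beta\rho_{t-i}$;
\item[(c)] $\E_t[g_t\cdot(k/\beta)^{H_t}]\ll_\beta\rho_t$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Put $a=1/\log y_t$ and write $s^a=\sum_{d|s}h(d)$, so that $0\leq h(q^e)\leq aq^{ea}\log q$. The left side is $\ll\E_tG$ times
$$\prod_{q\leq y_t}\sum_{e\geq0}\frac{h(q^e)\psi(q^e)}{q^e}=\prod_{q\leq y_t}\Big(1+O\Big(\frac{a\log q}q\Big)\Big)\ll1.$$

(b) Put $n=t-i$. Only the primes in $(y_i,y_t]$ matter. Removing the squarefull part $d$ of an integer composed of them costs a factor at most $k^{\Omega(d)}$, and $\sum_dk^{\Omega(d)}/d\ll1$. The squarefree integers with block counts $b_1,\dots,b_n$ have reciprocal sum at most $\prod_j\sigma^{b_j}/b_j!$. Since $V_t/V_i\ll e^{-\sigma n}$, Lemma \ref{ballot} gives
\begin{align*}
\E_t\beta^{-H_{i,t}}&\ll(\sigma e^{1-\sigma})^n\,\E\big[\sigma^{W_n}\beta^{W_n-\max_{0\leq j\leq n}W_j}\big]\\
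&\ll\rho_n\sum_{a,h\geq0}(a+1)(h+1)\sigma^a(\sigma\beta)^{-h}\ll_\beta\rho_n.
\end{align*}

(c) Let $i\in[0,t]$ maximize $S_i(s)$. Write $s=s's''$, where $s'$ is $y_i$-smooth and $s''$ is $y_i$-rough. Then $H_i(s')=0$, $H_t(s)=H_{i,t}(s'')$ and $\Omega(s'')=t-i-H_t(s)$. Also
$$|\mathcal V(s)|\ll k^{\Omega(s'')}(1+\log s')^{k-1}\ll k^{\Omega(s'')+i}(s')^{1/\log y_i}.$$
Hence
$$g_t(s)(k/\beta)^{H_t(s)}\ll k^{-H_i(s')}(s')^{1/\log y_i}\beta^{-H_{i,t}(s'')}.$$
Sum the right side over all $i$. By independence, (a) and (b), the expectation is $\ll_\beta\sum_{i\leq t}\rho_i\rho_{t-i}\ll\rho_t$.
\end{proof}

\section{Proof of the order of magnitude}
From now on $u$ is a large fixed parameter and $N$ is large in terms of $u$. Let $L$ be maximal with $y_L\leq N^{1/u}$, and put
$$z:=y_L,\qquad X:=N^k,\qquad\nu(n):=k^{-H_L(n)}.$$
We drop the index $L$ from $H_L,g_L,\rho_L,V_L,\Pb_L,\E_L$, and write $\sm(n)$ for the $z$-smooth part of $n$. Implied constants do not depend on $u$ unless this is indicated. Since $\log z\asymp(\log N)/u$, Proposition \ref{table} gives
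\begin{equation}\label{Xrho}
X\rho\asymp u^\delta M_k(N).
\end{equation}
Moreover $\nu(n)\leq\nu(qn)\leq k\nu(n)$, and $\E\nu,\E g\ll\rho$ by Lemma \ref{means}.

\subsection{The shape of an entry}
Call $(s,\mathbf v,b_1,\dots,b_k)$ a \emph{regular tuple} if $s\leq N^{1/16}$ is $z$-smooth, $\mathbf v\in\mathcal V(s)$, and each $b_i$ is $z$-rough with
$$e^{-u}Ne^{-v_i}<b_i\leq Ne^{-v_i}.$$
Its \emph{value} is $sb_1\cdots b_k$, which is at most $e^kX$.

\begin{lem}\label{shape}
There are $\ll Xg(s)\Pb(s)$ regular tuples with a given $s$. All but $O(e^{-u/64}X\rho)$ entries are values of regular tuples.
\end{lem}
\begin{proof}
If $a_1\cdots a_k=sb$, we can write $a_i=s_ib_i$ with $\prod s_i=s$ and $\prod b_i=b$. So $b_i\leq Ne^{-v_i}$ for some $\mathbf v\in\mathcal V(s)$. Suppose that $t\leq L$ and that $s\leq N^{1/16}$ is $y_t$-smooth. The number of such $(\mathbf v,b_1,\dots,b_k)$ with every $b_i$ being $y_{t-1}$-rough (no condition if $t=0$) is
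\begin{equation}\label{boxes}
\ll\frac{|\mathcal V(s)|X}{s(\log y_t)^k}\asymp Xg_t(s)\Pb_t(s).
\end{equation}
With $t=L$ this gives the first claim. Requiring $b_i\leq e^{-u}Ne^{-v_i}$ for some $i$ saves a factor $e^{-u}$. Hence all but $O(e^{-u}X\rho)$ entries with $\sm(n)\leq N^{1/16}$ are values of regular tuples.

If $\sm(n)>N^{1/16}$, we use Shiu's decomposition \cite{Sh}. Multiply the prime factors of $n$ in increasing order, and let $s$ be the last partial product not exceeding $N^{1/16}$. Then $s>N^{1/16}/z\geq N^{1/32}$. If $t\leq L$ is least such that $s$ is $y_t$-smooth, then \eqref{boxes} applies to $b=n/s$. By Lemma \ref{means}(a),(c), the number of these entries is
$$\ll X\sum_{t\leq L}\rho_t\exp\Big(-\frac{\log N}{32\log y_t}\Big)\ll e^{-u/64}X\rho.$$
Here we used that $\log N/\log y_t$ is both $\geq u$ and $\gg e^{\sigma(L-t)}$, while $\rho_t\ll e^{O(L-t)}\rho$.
\end{proof}

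\subsection{A mean value estimate}
\begin{lem}\label{mv}
Let $(w,\vartheta)$ be one of the following pairs:
\begin{enumerate}
\item[(i)] $w=1$ and $\vartheta=1$;
\item[(ii)] $w(n)$ counts the divisors of $n$ composed of primes from one given block $D_t$, $t\leq L$, and $\vartheta=1$;
\item[(iii)] $w$ is the indicator of having no prime factor in $\ell$ given blocks among $D_1,\dots,D_L$, and $\vartheta=e^{-\sigma\ell}$.
\end{enumerate}
Put $G=\nu w$. Then for $x\geq N$ and every prime $p$,
$$\sum_{n\leq x}G(n)^2\ll\vartheta x\rho,\qquad\sum_{\substack{n<n'\leq x\\p\mid n'-n}}G(n)G(n')\ll\vartheta\frac{(x\rho)^2}p.$$
In particular, if $|a(n)|\leq G(n)$, then
$$\sum_\chi\Big|\sum_{n\leq x}a(n)\chi(n)\Big|^2\ll\vartheta\big(px\rho+(x\rho)^2\big).$$
\end{lem}
\begin{proof}
Let $s^\circ$ be obtained from $s$ by deleting the primes of the given blocks. Then $\E\nu(s^\circ)\leq\E\nu\ll\rho$. In case (ii), $\nu(s)w(s)^2\leq\nu(s^\circ)(4k)^{\Omega_t(s)}$. In case (iii), $\nu(s)w(s)^2=\nu(s^\circ)w(s)$. By independence, $\E[\nu w^2]\ll\vartheta\rho$ in all cases. Mertens' theorem for the primes in $(z,x]$ then gives
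$$\sum_{n\leq x}\nu(n)w(n)^2/n\ll\vartheta\rho\log x.$$
Both $G$ and $G^2$ are at most $\nu w^2$. Both satisfy the hypothesis of Lemma \ref{henriot} with $A=4k^2$, provided $y_0\geq(4k^2)^{1/\eps_0}$. Apply that lemma and sum over $h=jp$, $j\leq x/p$, noting that any fixed power of $j/\varphi(j)$ is bounded on average. The last claim follows by orthogonality.
\end{proof}

\subsection{A weight on the entries}\label{weightsec}
For $q\in D_t$ put $\bar q:=\exp(t^{-3}\lceil t^3\log q\rceil)$, and extend $s\mapsto\bar s$ completely multiplicatively. A \emph{cell} is a non-empty set consisting of all primes of one block with a given value of $\bar q$.

Let $\mathcal S_0$ be the set of integers $s$ composed of primes in $(y_0,z]$ with
$$S_t(s)\leq0\quad(t\leq L),\qquad S_L(s)=0.$$
Such an $s$ has $\Omega(s)=L$, $\nu(s)=1$ and $\Omega_t(s)\leq t$. Hence each divisor $d$ of $s$ satisfies $d\leq\bar d\leq e^2d$.

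Put $\kappa(n):=\prod_{q^e\|n,\,q\leq z}1/e!$. The sum of $\kappa(s)/s$ over the $s\in\mathcal S_0$ with given counts $\Omega_t$ is $\prod_t\sigma_t^{\Omega_t}/\Omega_t!$. Since $\sum t/y_t\ll1$, Lemma \ref{ballot} gives
\begin{equation}\label{mass}
\sum_{s\in\mathcal S_0}\frac{\kappa(s)}s\asymp(e\sigma)^LL^{-3/2}\asymp\rho\log z.
\end{equation}
By Lemma \ref{means}(a) with $G=\nu$, the terms with $\bar s>z^{C_0}$ contribute $\ll e^{-C_0}\rho\log z$. We fix $C_0=C_0(k)$ so that \eqref{mass} also holds for
$$\mathcal S:=\{s\in\mathcal S_0:\bar s\leq z^{C_0}\}.$$

Write $s\in\mathcal S_0$ as $q_1\cdots q_L$. A \emph{colouring} $\xi:[L]\to[k]$ gives factors $s_i(\xi):=\prod_{\xi(j)=i}q_j$. If $s=\sm(n)\in\mathcal S$, let $\Phi(n)$ be the number of $(\xi,b_1,\dots,b_k)$ such that
\begin{equation}\label{window}
b_1\cdots b_k=n/s,\qquad N/2<\overline{s_i(\xi)}\,b_i\leq N\quad(1\leq i\leq k).
\end{equation}
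Otherwise put $\Phi(n):=0$. For a parameter $C\geq1$ define
$$f_0:=\kappa\Phi,\qquad\Psi:=\Phi\one_{\Phi\leq C},\qquad f:=\kappa\Psi.$$
These functions are supported on entries, and $0\leq f\leq\Psi\leq C\nu$. By construction, \emph{for $y_0<q\leq z$ the value $\Psi(qm)$ depends only on $m$ and on the cell of $q$}.

\begin{lem}\label{weight}
We have $\sum_nf_0(n)\asymp X\rho$. For each $\eps>0$ there is $C=C(k,u,\eps)$ such that $\sum_nf(n)\geq(1-\eps)\sum_nf_0(n)$.
\end{lem}
The proof uses a fractional moment, as in \cite{K}, and chains of partitions in the spirit of the flags of \cite{FGK}.
\begin{proof}
Given $s\in\mathcal S$ and $\xi$, there are $\asymp X/(s(\log z)^k)$ choices of $z$-rough $b_i$ satisfying the inequalities in \eqref{window}. There are $k^L\asymp(\log z)^{k-1}$ colourings, so the first claim follows from \eqref{mass}.

Let $\Delta(s,\xi)$ be the number of colourings $\xi'$ with $|\log(s_i(\xi')/s_i(\xi))|\leq3$ for all $i$. The integer $n/s$ has $O(u)$ prime factors, hence at most $U=U(k,u)$ factorizations $b_1\cdots b_k$. If $\Phi(n)>C$, one of them accounts for at least $\Phi(n)/U$ colourings. Each of these colourings has $\Delta(s,\xi)>C/U$. Therefore
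$$\sum_n(f_0(n)-f(n))\ll\frac{UX}{(\log z)^k}\sum_{s\in\mathcal S_0}\frac{\kappa(s)}s\,\#\{\xi:\Delta(s,\xi)>C/U\}.$$
Consider the following experiment. Choose independent Poisson variables $\Omega_1,\dots,\Omega_L$ of mean $1$. Draw $\Omega_t$ independent primes from $D_t$, taking $q$ with probability $1/(\sigma_tq)$. Colour all these primes independently and uniformly. The product of the primes equals a given $s\in\mathcal S_0$ with probability at least $(e\sigma)^{-L}\kappa(s)/s$. Let $\mathcal E$ be the event that it lies in $\mathcal S_0$. By Markov's inequality, it suffices to find $\gamma=\gamma(k)\in(0,1)$ such that, in this experiment,
\begin{equation}\label{fractional}
\E[\Delta^\gamma\one_{\mathcal E}]\ll L^{-3/2}.
\end{equation}

Condition on counts $\Omega_t$ for which $\mathcal E$ holds, and on $\xi$. Let $t(j)$ be the block index of the $j$-th prime. Given $\xi'$, let $\Pi_t$ be the partition of $[k]$ into the connected components of the graph with edges $\{\xi(j),\xi'(j)\}$, $t(j)\geq t$. Thus $\Pi_{L+1}$ consists of singletons, and $\Pi_t$ gets coarser as $t$ decreases. Put $r(\Pi):=k-|\Pi|$.

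Scanning the blocks downwards, choose a spanning forest with $r(\Pi_t)-r(\Pi_{t+1})$ edges from block $t$. The vectors $\mathbf e_{\xi'(j)}-\mathbf e_{\xi(j)}\in\mathbb R^k$ belonging to its edges are linearly independent. Fix all the other primes. If $\xi'$ is counted by $\Delta$, the logarithm of each forest prime is then confined to an interval of length $O(1)$. For a prime of $D_t$ this has probability $\ll e^{-\sigma t}$, by Chebyshev's bound. So $\xi'$ is counted with probability $\ll\prod_{t\leq L}e^{-\sigma r(\Pi_t)}$.

Given the chain $(\Pi_t)$, the colour $\xi'(j)$ must lie in the part of $\Pi_{t(j)}$ containing $\xi(j)$. Call this part $\Pi_{t(j)}[\xi(j)]$. Then
$$\E[\Delta\mid(\Omega_t),\xi]\ll\sum_{(\Pi_t)}\prod_te^{-\sigma r(\Pi_t)}\prod_j\big|\Pi_{t(j)}[\xi(j)]\big|.$$
Use Jensen's inequality and the subadditivity of $x^\gamma$, and then average over $\xi$. With
$$a(\Pi):=\frac1k\sum_{P\in\Pi}|P|^{1+\gamma},\qquad\theta(\Pi):=a(\Pi)e^{-\gamma\sigma r(\Pi)},$$
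we obtain
\begin{equation}\label{chains}
\E[\Delta^\gamma\mid(\Omega_t)]\ll\sum_{(\Pi_t)}\prod_{t\leq L}\theta(\Pi_t)\prod_{t\leq L}a(\Pi_t)^{\Omega_t-1}.
\end{equation}
We have $\theta=1$ for the partition into singletons and for the partition with one part. For any other partition, $\log\theta(\Pi)$ vanishes at $\gamma=0$ and has derivative there equal to
$$\frac1k\sum_{P\in\Pi}\big(|P|\log|P|-k\sigma(|P|-1)\big)<0.$$
Indeed, $x\log x-k\sigma(x-1)$ is strictly convex and vanishes at $x=1$ and $x=k$. Fix $\gamma$ so small that $\theta\leq\theta_0<1$ for all these intermediate partitions.

Let $t^*$ be the largest $t$ for which $\Pi_t$ is not the partition into singletons, with $t^*=0$ if there is none. Since $a(\Pi_t)\geq a(\Pi_{t+1})$ and $S_t\leq0$, summation by parts gives
$$\prod_{t\leq L}a(\Pi_t)^{\Omega_t-1}=\prod_{t\leq L}\Big(\frac{a(\Pi_t)}{a(\Pi_{t+1})}\Big)^{S_t}\leq e^{cS_{t^*}}$$
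for some $c=c(k)>0$. The intermediate partitions in a chain occupy $\ell\geq0$ consecutive places ending at $t^*$. There are $\ll(\ell+1)^k$ chains with given $t^*$ and $\ell$, and $\sum_\ell(\ell+1)^k\theta_0^\ell\ll1$. So \eqref{chains} is $\ll\sum_{0\leq t\leq L}e^{cS_t}$. Applying Lemma \ref{ballot} before and after time $t$, with $S_t=-h$, we conclude that
$$\E[\Delta^\gamma\one_{\mathcal E}]\ll\sum_{t=0}^L\sum_{h\geq0}\frac{e^{-ch}(h+1)^2}{(t+1)^{3/2}(L-t+1)^{3/2}}\ll L^{-3/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{order}]
Both claims are trivial for bounded $N$. For the first, fix $u=u(k)$ and take $\eps=1/2$ in Lemma \ref{weight}. By Cauchy--Schwarz and Lemma \ref{mv},
\begin{equation}\label{CS}
R_k(N,p)\geq\frac{(\sum_nf(n))^2}{\sum_{n\equiv n'\,(p)}f(n)f(n')}\gg\frac{(X\rho)^2}{X\rho+(X\rho)^2/p}.
\end{equation}
By \eqref{Xrho} this is $\gg\min\{p,M_k(N)\}$.

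Now let $M_k(N)=o(p)$ and $\eps>0$, and fix $\beta\in(1/\sigma,k)$. By Lemmas \ref{shape} and \ref{means}(c), there are $\ll(e^{-u/64}+(\beta/k)^h)X\rho$ entries with $H(n)>h$. Choosing $u$ and then $h$ large makes this at most $\eps M_k(N)$. The other entries have $\nu(n)\geq k^{-h}$. By Lemma \ref{mv}, they contain $\ll k^{2h}(X\rho)^2/p=o(M_k(N))$ pairs of distinct congruent integers. This proves the second claim.
\end{proof}

\section{Proof sketch of Theorem \ref{main}}
This section is only a guide to the next two.

\subsection{Covering almost all classes}
We must remove the constant lost in \eqref{CS}. Equivalently, the non-principal characters must contribute a negligible part of the second moment of $\sum_nf(n)\chi(n)$. Although $f$ is not multiplicative, $\Psi$ does not distinguish primes in the same cell. So a character sum over a cell can be factored out exactly.

This allows us to run the iteration over scales of Matom\"aki and Radziwi\l\l\ \cite{MR}, which was adapted to characters by Klurman, Mangerel and Ter\"av\"ainen \cite{KMT}. As in \cite{MR2}, Henriot's bound replaces the usual mean value theorem, so that the sparsity of the table costs nothing. At most $p^{\eta/2}$ characters survive the iteration. For these we majorize one variable $b_i$ by sieve weights and use \eqref{hyp}.

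\subsection{Missing a positive proportion of classes}
Suppose that $M_k(N)\asymp\lambda p$. We single out a set of ``candidates'', defined through $\sm(n)$ alone, which contains nearly all entries. A residue class holds $\mu\ll\lambda u^{0.89}$ candidates on average. The sieve controls the smooth parts of $u^{0.9}$ integers at once. So we can compute enough moments of the number of candidates, in the manner of Gallagher \cite{Ga}, to find about $e^{-\mu}p$ classes containing none. A weighted form of the same computation shows that most of these classes contain no other entry either. The restriction $k\leq3$ is what keeps the exponent $0.89$ below $1$.

\section{The sufficient condition}
Let $k\geq2$, and assume \eqref{hyp} and $M_k(N)/p\to\infty$. Recall that \eqref{hyp} holds for $k\leq3$ by Burgess' bound. Decreasing $N$ if necessary, we may suppose that $p\leq X\leq p^{3/2}$. Then $N<p$, so every entry is coprime to $p$.

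Fix a small $\eps>0$. We choose in turn $u$ large in terms of $k,\eta,\eps$, then $C$ as in Lemma \ref{weight}, and then a large integer $t_1$. Finally we let $p\to\infty$. Put $F(\chi):=\sum_nf(n)\chi(n)$, so that $F(\chi_0)\asymp X\rho$. The first inequality of \eqref{CS} reads
$$R_k(N,p)\geq(p-1)F(\chi_0)^2\Big/\sum_\chi|F(\chi)|^2.$$
It therefore suffices to prove that
\begin{equation}\label{goal}
\sum_\chi|F(\chi)|^2\leq(1+O(\eps))F(\chi_0)^2.
\end{equation}
We begin with small sets of characters.

\begin{lem}\label{few}
If $\mathcal U$ is a set of at most $p^{\eta/2}$ characters, then
$$\sum_{\chi\in\mathcal U}|F(\chi)|^2\leq(1+O(\eps))F(\chi_0)^2.$$
\end{lem}
\begin{proof}
The function $f_0$ places mass $\kappa(s)$ at $sb_1\cdots b_k$ for each $s\in\mathcal S$, each $\xi$, and all $z$-rough $b_i$ satisfying the inequalities in \eqref{window}. Define $f^+\geq f_0$ by replacing the condition that $b_1$ be $z$-rough with the weight $\sum_{d|b_1}\lambda_d^+$. Here we use Lemma \ref{fund} with $\varrho=1$, with all primes up to $z$, and with $z^v=p^{\eta/2}$. Thus $v\geq\eta u/2$. Let $F^+(\chi):=\sum_nf^+(n)\chi(n)$.

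For large $u$ we have $z^{C_0}\leq p^{\eta/4}$. So $b_1$ runs over an interval $(x/2,x]$ with $x\geq p^{1/k-\eta/4}$. By Lemma \ref{fund}, the total weight of this interval is at most $1+\eps$ times its number of $z$-rough integers. Hence $F^+(\chi_0)\leq(1+O(\eps))F(\chi_0)$. For $\chi\neq\chi_0$, \eqref{hyp} gives
$$\sum_d\lambda_d^+\chi(d)\sum_{x/(2d)<b\leq x/d}\chi(b)\ll xp^{-\eta}\log p,$$
and so $F^+(\chi)\ll p^{-\eta}(\log p)^2F(\chi_0)$.

We finish with the Hal\'asz--Montgomery argument. The sum in the statement equals
$$\Sigma:=\sum_nf(n)\sum_{\chi\in\mathcal U}\overline{F(\chi)}\chi(n).$$
By Cauchy--Schwarz and $f\leq f^+$,
\begin{align*}
\Sigma^2&\leq F(\chi_0)\sum_{\chi,\chi'\in\mathcal U}\overline{F(\chi)}F(\chi')F^+(\chi\overline{\chi'})\\
&\leq F(\chi_0)\,\Sigma\,\Big(F^+(\chi_0)+|\mathcal U|\max_{\chi\neq\chi_0}|F^+(\chi)|\Big).
\end{align*}
The lemma follows.
\end{proof}

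Put $t_j:=4^{j-1}t_1$, and let $J$ be maximal with $t_J\leq L/4$. Let $\mathscr C_j$ be the family of cells in the blocks $D_t$ with $t_j<t\leq2t_j$. For a cell $\cC$, let $Q_\cC$ be its least prime and put $P_\cC(\chi):=\sum_{q\in\cC}\chi(q)$. Then $\cC\subset[Q_\cC,eQ_\cC]$. The block $D_t$ has $\ll t^3e^{\sigma t}$ cells, so for large $t_1$
\begin{equation}\label{sizes}
|\mathscr C_j|\leq e^{2t_j},\qquad e^{\sigma t_j}\ll\log Q_\cC\ll e^{2\sigma t_j}\quad(\cC\in\mathscr C_j).
\end{equation}
Let $\alpha:=\eta/8$ and $\alpha_j:=\alpha(1-2^{-j})$. For $j\leq J$, let $\mathcal X_j$ be the set of characters for which $j$ is the least index such that
$$|P_\cC(\chi)|\leq Q_\cC^{1-\alpha_j}\qquad\text{for all }\cC\in\mathscr C_j.$$
Let $\mathcal U$ consist of the remaining characters.

Each $\chi\in\mathcal U$ has $|P_\cC(\chi)|>Q_\cC^{1-\alpha}$ for some $\cC\in\mathscr C_J$. Fix $\cC$, and put $Q=Q_\cC$ and $\ell=\lfloor\log p/\log(eQ)\rfloor$. Products of $\ell$ primes of $\cC$ are at most $p$, so
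$$\sum_\chi|P_\cC(\chi)|^{2\ell}\leq p\,\ell!\,(eQ)^\ell.$$
Since $L/16<t_J\leq L/4$, we have $(\log p)^{1/16}\ll_u\log Q\ll(\log p)^{1/2}$. Hence $\ell!e^\ell=p^{o(1)}$ and $Q^\ell=p^{1-o(1)}$. So $\cC$ accounts for at most $p^{2\alpha+o(1)}$ characters. As $|\mathscr C_J|=p^{o(1)}$, we get $|\mathcal U|\leq p^{\eta/2}$.

Thus Lemma \ref{few} applies to $\mathcal U$. The next lemma, summed over $j$ with $t_1$ large in terms of $C$ and $\eps$, gives \eqref{goal} and completes the proof of sufficiency.

\begin{lem}
For $1\leq j\leq J$ we have $\sum_{\chi\in\mathcal X_j}|F(\chi)|^2\ll C^2e^{-\sigma t_j}(X\rho)^2$.
\end{lem}
\begin{proof}
By \eqref{Xrho} we may assume that $X\rho\geq y_{2t_1}p$. Let $I$ be the set of primes in the cells of $\mathscr C_j$, and let $\Omega_I$ count prime factors in $I$ with multiplicity. The definition of $\kappa$ gives
$$\Omega_I(n)\kappa(n)=\sum_{qm=n,\ q\in I}\kappa(m).$$
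Since $\Psi(qm)=\Psi(Q_\cC m)$ for $q\in\cC$, we obtain the exact identity
\begin{equation}\label{ramare}
F(\chi)=\sum_{\Omega_I(n)=0}f(n)\chi(n)+\sum_{\cC\in\mathscr C_j}P_\cC(\chi)F_\cC(\chi),
\end{equation}
where
$$F_\cC(\chi):=\sum_{m\leq X/Q_\cC}\frac{\kappa(m)\Psi(Q_\cC m)}{\Omega_I(m)+1}\chi(m).$$
The coefficients of $F_\cC$ are at most $Ck\nu(m)$. By Lemma \ref{mv}(iii), the first term in \eqref{ramare} has second moment $\ll C^2e^{-\sigma t_j}(X\rho)^2$. Now fix $\cC\in\mathscr C_j$ and write $Q=Q_\cC$.

If $j=1$, then $X\rho/Q\geq p$, and Lemma \ref{mv}(i) gives
$$\sum_{\chi\in\mathcal X_1}|P_\cC F_\cC|^2\ll Q^{2-2\alpha_1}C^2(X\rho/Q)^2=C^2Q^{-\alpha}(X\rho)^2.$$

If $j\geq2$, each $\chi\in\mathcal X_j$ has $|P_\cD(\chi)|>Q_\cD^{1-\alpha_{j-1}}$ for some $\cD\in\mathscr C_{j-1}$. Fix $\cD$, let $\mathcal X_{j,\cD}$ be the set of these $\chi$, and put $\ell:=\lceil\log Q/\log Q_\cD\rceil$. The sum $P_\cD^\ell F_\cC$ is supported on $n\leq x:=(eQ_\cD)^\ell X/Q$, and $x\geq X$. Since $\nu(m)\leq\nu(n)$ for $m|n$, its coefficients are at most $Ck\,\ell!\,\nu(n)w(n)$. Here $w$ is as in Lemma \ref{mv}(ii), for the block of $\cD$. Therefore
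\begin{align*}
\sum_{\chi\in\mathcal X_{j,\cD}}|P_\cC F_\cC|^2&\leq Q^{2-2\alpha_j}Q_\cD^{-2\ell(1-\alpha_{j-1})}\sum_\chi|P_\cD^\ell F_\cC|^2\\
&\ll C^2(\ell!e^\ell)^2Q^{-2\alpha_j}Q_\cD^{2\ell\alpha_{j-1}}(X\rho)^2\\
&\leq C^2(e\ell)^{2\ell}Q_\cD\,Q^{-2\alpha2^{-j}}(X\rho)^2,
\end{align*}
where we used $Q_\cD^\ell\leq QQ_\cD$. By \eqref{sizes} and $t_j=4t_{j-1}$,
$$\log\big((e\ell)^{2\ell}Q_\cD\big)\ll t_je^{-\sigma t_j/4}\log Q.$$
For large $t_1$ the left side is thus at most $\alpha2^{-j}\log Q$, for every $j\geq2$. Summing over $\cD$, we have for all $j\geq1$
$$\sum_{\chi\in\mathcal X_j}|P_\cC F_\cC|^2\ll C^2e^{t_j}Q^{-\alpha2^{-j}}(X\rho)^2\leq C^2e^{-5t_j}(X\rho)^2,$$
again by \eqref{sizes} and for large $t_1$. Cauchy--Schwarz over $\cC$ in \eqref{ramare} costs a factor $|\mathscr C_j|^2\leq e^{4t_j}$. Since $\sigma<1$, the lemma follows.
\end{proof}

\section{The necessary condition}
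Let $k\in\{2,3\}$. If \eqref{cond} fails, then $M_k(N)\leq\lambda p$ for some fixed $\lambda\geq1$ along a sequence of primes. We shall find $u=u(\lambda)$ such that at least $e^{-u}p$ classes contain no entry, once $p$ is large. In this section $o(1)$ refers to $p\to\infty$ with $\lambda$ and $u$ fixed.

Increasing $N$, we may assume that $M_k(N)\asymp\lambda p$. Put $K:=\lceil e^kX/p\rceil$. Then $z<p$, $K\to\infty$, $K=N^{o(1)}$, and $K\rho\asymp\lambda u^\delta$ by \eqref{Xrho}.

Set $\beta:=1.01/\sigma$. Then $\log\beta=0.376\ldots$ for $k=2$ and $\log\beta=0.609\ldots$ for $k=3$. In both cases
\begin{equation}\label{numerics}
\delta+\log\beta<0.89,\qquad\delta<\log(k/\beta).
\end{equation}
Define
$$\mathcal B:=\{s\ z\text{-smooth}:\ s\leq z^{\log u},\ H(s)\leq\log u,\ g(s)\geq1/u\}.$$
For $1\leq r\leq p$, let $Y(r)$ be the number of $0\leq j<K$ with $\sm(r+jp)\in\mathcal B$. Let $Z(r)$ be the number of regular tuples with $s\notin\mathcal B$ whose value is congruent to $r$ modulo $p$. If $Y(r)=Z(r)=0$, then the class $r$ can contain only the exceptional entries of Lemma \ref{shape}.

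We write $\langle\cdot\rangle$ for the average over $r$. By Lemma \ref{means}(b),
\begin{equation}\label{mu}
\mu:=K\Pb(\mathcal B)\ll K\rho\,u^{\log\beta}\ll\lambda u^{0.89}.
\end{equation}
If $s\notin\mathcal B$, then $s>z^{\log u}$, or $H(s)>\log u$, or else $H(s)\leq\log u$ and $g(s)<1/u$. So Lemmas \ref{shape} and \ref{means} give
$$\langle Z\rangle\ll K\,\E[g\one_{s\notin\mathcal B}]\ll\lambda u^\delta\big(u^{-1}+u^{-\log(k/\beta)}+u^{\log\beta-1}\big).$$
By \eqref{numerics} we have $\langle Z\rangle\leq1/4$ for large $u$. Put $m:=2\lfloor u^{0.9}\rfloor$.

\begin{prop}\label{moments}
We have
\begin{align*}
\Big\langle\binom Yi\Big\rangle&=\big(1+O(e^{-u/9})\big)\frac{\mu^i}{i!}+o(1)&&(0\leq i\leq m+1),\\
\Big\langle Z\binom Yi\Big\rangle&=\big(1+O(e^{-u/9})\big)\langle Z\rangle\frac{\mu^i}{i!}+o(1)&&(0\leq i\leq m).
\end{align*}
\end{prop}

We need two lemmas. Let $\mathbf r$ be distributed according to Haar measure on $\prod_{q\leq z}\mathbb Z_q$, and define $\sm(\mathbf r)$ through the $q$-adic valuations. Then $\sm(\mathbf r)$ has the law $\Pb(s)=V/s$.

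\begin{lem}\label{kubilius}
Consider at most $m+1$ integer forms $c_hx+d_h$, positive on an interval $I$, and $z$-smooth integers $s_h$. Suppose that some $z$-smooth $Q_0\leq N^{1/8}$ is divisible by each $s_h$ and by every prime $q\leq z$ dividing some $c_h$. Then the number of integers $x\in I$ with $\sm(c_hx+d_h)=s_h$ for all $h$ is
$$\big(1+O(e^{-u/9})\big)\,|I|\,\Pb\big(\sm(c_h\mathbf r+d_h)=s_h\ \forall h\big)+O_u(N^{2/5}).$$
\end{lem}
\begin{proof}
Put $Q:=Q_0^2\prod_{q\leq2m+2}q\ll_uN^{1/4}$. The conditions at primes dividing $Q$ depend only on $x$ modulo $Q$. In each class satisfying them, we must remove $\varrho(q)\leq m+1$ classes modulo every other prime $q\leq z$. Apply Lemma \ref{fund} with $z^v=N^{1/8}$, so that $v\geq u/8$. The count in the class is
$$\big(1+O(e^{-u/9})\big)\frac{|I|}Q\prod_{q\leq z,\ q\nmid Q}\Big(1-\frac{\varrho(q)}q\Big)+O(N^{1/8+o(1)}).$$
Summing over these classes gives the result, by the Chinese remainder theorem.
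\end{proof}

\begin{lem}\label{gallagher}
Let $0\leq i\leq m$, and let $G_0,\dots,G_i$ be functions on the $z$-smooth integers with $0\leq G_h\ll_ug$. Uniformly for $0\leq j_0<K$,
$$\sum_{j_1,\dots,j_i}\E\prod_{h=0}^iG_h\big(\sm(\mathbf r+j_hp)\big)=K^i\prod_{h=0}^i\E G_h+o(K^i\rho^{i+1}),$$
where the sum is over $0\leq j_1,\dots,j_i<K$ such that $j_0,\dots,j_i$ are distinct.
\end{lem}
\begin{proof}
In this proof constants may depend on $u$. Let $\pi'_q$ be the joint law of the $q$-adic valuations of the $\mathbf r+j_hp$, and let $\pi_q$ be the product of its marginals. Let $\mathcal Q$ be a set of primes $\leq z$. A signed measure $\phi$ on the valuations at $\mathcal Q$ may be viewed as a measure on tuples $(d_0,\dots,d_i)$ of integers composed of primes from $\mathcal Q$. Put
$$\|\phi\|:=\sum_{d_0,\dots,d_i}|\phi(d_0,\dots,d_i)|\prod_h\tau_k(d_h).$$
If $d$ is the $\mathcal Q$-part of $s$, then \eqref{glip} gives $G_h(s)\ll\tau_k(d)g(s/d)$ and $\E g(s/d)\ll\E g\ll\rho$. Hence, uniformly in $\mathcal Q$,
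\begin{equation}\label{perturb}
\int\prod_hG_h\ d\Big(\phi\otimes\bigotimes_{q\notin\mathcal Q}\pi_q\Big)\ll\rho^{i+1}\|\phi\|.
\end{equation}
Put $\eps_q:=\|\pi'_q-\pi_q\|$. We always have $\eps_q\ll1/q$. If $q$ divides none of the differences $j_h-j_{h'}$, then at most one valuation is non-zero under $\pi'_q$. Since $\pi'_q$ and $\pi_q$ have the same marginals, this gives $\eps_q\ll1/q^2$.

Each of these non-zero differences is divisible by $q$ for a proportion $O(1/q)$ of the tuples. So, for fixed $y$, the sum $\sum_{q>y}\eps_q$ has average $\ll1/y$. Also $\prod_q(1+\eps_q)^3$ has bounded average, by H\"older's inequality and the bounded averages of the powers of $n/\varphi(n)$.

Expand $\bigotimes_q(\pi_q+(\pi'_q-\pi_q))$. By \eqref{perturb}, replacing $\pi'_q$ with $\pi_q$ for all $q>y$ changes the expectation by
$$\ll\rho^{i+1}\Big(\sum_{q>y}\eps_q\Big)\prod_q(1+\eps_q)\leq\rho^{i+1}\Big(\sum_{q>y}\eps_q\Big)^{1/2}\prod_q(1+\eps_q)^{3/2}.$$
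By Cauchy--Schwarz, this is $\ll\rho^{i+1}y^{-1/2}$ on average.

As $K\to\infty$, the vector $(\mathbf r+j_hp)_h$, with random $j_1,\dots,j_i$, becomes equidistributed modulo any fixed $y$-smooth integer. So the average of $\bigotimes_{q\leq y}\pi'_q$ tends to $\bigotimes_{q\leq y}\pi_q$ pointwise. It also converges in the norm $\|\cdot\|$, since each valuation has a fixed geometric law and $\tau_k(q^e)$ is polynomial in $e$. By \eqref{perturb}, the small primes cause an error $o(\rho^{i+1})$ on average. There are $(1+o(1))K^i$ tuples, and $y$ is arbitrary, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moments}]
For large $u$ we have $z^{(m+1)\log u}\leq N^{1/16}$. So for $i\leq m+1$ there are at most $N^{1/16}$ tuples $(s_1,\dots,s_i)\in\mathcal B^i$, and each has product at most $N^{1/16}$. Note also that $\one_{\mathcal B}\leq ug$.

The first formula is trivial for $i=0$. For $i\geq1$, the number $i!\binom{Y(r)}i$ counts tuples of distinct $j_1,\dots,j_i$ with every $\sm(r+j_hp)\in\mathcal B$. Apply Lemma \ref{kubilius} to the forms $x+j_hp$ on $(0,p]$, and then Lemma \ref{gallagher} with $i$ functions equal to $\one_{\mathcal B}$. This gives the first formula.

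For the second, fix the entries $s,\mathbf v,b_2,\dots,b_k$ of a regular tuple with $s\notin\mathcal B$. Put $c:=sb_2\cdots b_k$. For $0\leq j_0<K$, let $I$ be the interval of $x$ such that
$$e^{-u}Ne^{-v_1}<x\leq Ne^{-v_1},\qquad j_0p<cx\leq(j_0+1)p.$$
If $b_1=x\in I$, the tuple is counted by $Z(r)$ for $r=cx-j_0p$. Since $s\notin\mathcal B$, the index $j_0$ is not counted by $Y(r)$. We therefore have to count the $x\in I$ with
$$\sm(x)=1,\qquad\sm\big(cx+(j_h-j_0)p\big)\in\mathcal B\quad(1\leq h\leq i),$$
where $j_0,\dots,j_i$ are distinct. We use Lemma \ref{kubilius} with $Q_0=ss_1\cdots s_i$. Summed over all the variables, its additive errors are
$$\ll_uN^{1/16}(\log N)^kN^{k-1}K^{m+1}N^{1/16}N^{2/5}=o(p).$$
Conditionally on $\sm(\mathbf r)=1$, which has probability $V=s\Pb(s)$, the element $c\mathbf r$ is uniformly distributed among the elements with smooth part $s$. Put
$$G^{(j_0)}(s):=\frac sp\sum_{\mathbf v,b_2,\dots,b_k}|I|$$
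for $s\notin\mathcal B$ with $s\leq N^{1/16}$, and $G^{(j_0)}(s):=0$ otherwise. We find that $i!\langle Z\binom Yi\rangle$ equals, up to an additive $o(1)$,
$$\big(1+O(e^{-u/9})\big)\sum_{\substack{j_0,\dots,j_i\\\text{distinct}}}\E\Big[G^{(j_0)}\big(\sm(\mathbf r+j_0p)\big)\prod_{h=1}^i\one_{\mathcal B}\big(\sm(\mathbf r+j_hp)\big)\Big].$$
We have $|I|\leq p/c$, and each $b_h$ ranges over a set with reciprocal sum $\ll_u1/\log z$. Hence
$$G^{(j_0)}(s)\ll_u|\mathcal V(s)|(\log z)^{1-k}\ll g(s).$$
By Lemma \ref{gallagher} and the boundedness of $K\rho$, the last sum over $j_0,\dots,j_i$ is $\zeta\mu^i+o(1)$, where $\zeta:=\sum_{j_0}\E G^{(j_0)}$. The case $i=0$ shows that $\zeta=(1+O(e^{-u/9}))\langle Z\rangle+o(1)$. This proves the second formula.
\end{proof}

We can now conclude. Since $m$ is even, Bonferroni's inequalities give
$$\one_{Y=Z=0}\geq(1-Z)\one_{Y=0}\geq\sum_{i=0}^{m+1}(-1)^i\binom Yi-Z\sum_{i=0}^m(-1)^i\binom Yi.$$
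Averaging and using Proposition \ref{moments},
$$\langle\one_{Y=Z=0}\rangle\geq(1-\langle Z\rangle)e^{-\mu}-O\Big(\frac{\mu^m}{m!}+e^{\mu-u/9}\Big)-o(1).$$
By \eqref{mu}, the ratio $\mu/m$ is as small as we please when $u$ is large in terms of $\lambda$. In particular $\mu^m/m!\leq e^{-m}$, and the right side is at least $e^{-\mu}/2$ for large $p$.

By Lemma \ref{shape}, the exceptional entries occupy $\ll\lambda u^\delta e^{-u/64}p$ classes. For large $u$ this is less than $e^{-\mu}p/4$. Hence at least $e^{-\mu}p/4\geq e^{-u}p$ classes contain no entry, and $R_k(N,p)\leq(1-e^{-u})p$. This completes the proof of Theorem \ref{main}.\qed

\end{document}
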